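\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Coeff}{\operatorname{Coeff}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{{\mathcal A}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ot}{\otimes}
\newcommand{\ol}{\overline}
\newcommand{\inv}{^{-1}}
\newcommand{\tp}{^{\mathrm{top}}}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{plain}
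\newtheorem{theo}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\numberwithin{equation}{section}

\title[Quantum reductive groups]{Quantum reductive groups without a
prescribed representation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the quantized function algebras of connected reductive
groups by conditions that involve no root system, fusion rule or braiding. A
compact quantum group is a twisted Drinfeld--Jimbo deformation if and only
if it is coamenable, its Hopf algebra has no zero divisors, and its maximal
Kac subgroup is a torus. A parallel theorem, for noetherian cosemisimple
Hopf algebras, needs no compact form.
\end{abstract}

\maketitle

\section{Introduction}

The usual definitions of a quantum reductive group start from an ordinary
one. For Ohn \cite{Oh1}, as for Woronowicz \cite{Wo} in the compact case, a
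\emph{quantum $G$} is a cosemisimple Hopf algebra whose simple comodules have
the dimensions and tensor product multiplicities of a given connected
reductive group $G$. The classical theory runs in the other direction: it
starts from connectedness and complete reducibility, and arrives at a root
datum and at Weyl's character formula. We show that this can also be done
for quantum groups, provided the square of the antipode $S$ is far enough
from the identity. Here are the conditions we shall use.

\begin{df}
\label{maindef}
Let $\A$ be a cosemisimple Hopf algebra over $\C$.
\begin{enumerate}
\item $\A$ is \emph{amenable} if, for every comodule $W$, the matrix $N_W$ of
tensoring by $W$ has norm $\dim W$ on the $\ell^2$-space of the set of simple
comodules.
\item A \emph{torus} of $\A$ is a Hopf surjection $\pi:\A\to\OO(T)$, where
$T$ is an algebraic torus. We write $I$ for the kernel of $\pi$ and $P$ for
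the character lattice of $T$. Every comodule is then graded by weights in
$P$.
\item $T$ is a \emph{Cartan torus} if there is an additive map $s:P\to\R$
such that, on the weights of each simple comodule counted with multiplicity,
$s$ attains its maximum only once, and this highest weight determines the
comodule.
\item $T$ is \emph{generic} if no eigenvalue of $S^2$ on $I/I^2$ is a root of
unity.
\end{enumerate}
\end{df}

Finite Gelfand--Kirillov dimension implies amenability (test $N_W$ on the
dimension function cut off to a large ball, cf.\ \cite{BV}). The converse
fails, as the algebras of solvable groups show. We call $\A$ \emph{compact}
if it is the Hopf $*$-algebra of a compact quantum group. Amenability then
means that this quantum group is coamenable \cite[\S2.7]{NT}. The quotient of
a compact $\A$ by the ideal generated by the image of $S^2-1$ is its
\emph{Kac quotient}; it corresponds to the maximal Kac subgroup.

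The answer will be expressed in terms of the following finite data.

\begin{df}
A \emph{quantum root datum} (QRD) consists of the based root datum
$(P,\al_i,\al_i^\vee)$ of a connected reductive group $G$, with Cartan matrix
$a_{ij}=\langle\al_j,\al_i^\vee\rangle$, and of homomorphisms
$\chi_i:P\to\C^\times$ such that $q_i:=\chi_i(\al_i)$ is not a root of unity
and
\[
\chi_i(\al_j)\chi_j(\al_i)=q_i^{a_{ij}}\qquad\text{for all $i,j$.}
\]
It is \emph{unitary} if $q_i>1$ and
$|\chi_i(\mu)|^2=q_i^{\langle\mu,\al_i^\vee\rangle}$ for all $i$ and all
$\mu\in P$.
\end{df}

A QRD $\D$ defines a quantum $G$, denoted by $\A_\D$. These Hopf algebras are
familiar: they are the Drinfeld--Jimbo deformations of $\OO(G)$, with one
parameter for each simple factor, modified by the torus twists of
\cite{AST,HLT} and by the central twists of \cite{NY1}. We prove two
characterizations of them (theorems \ref{algtheo} and \ref{cpttheo}).
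\begin{itemize}
\item \emph{The $\A_\D$ are exactly the amenable cosemisimple Hopf algebras
that are noetherian domains and have a generic Cartan torus.}
\item \emph{The $\A_\D$ with $\D$ unitary are exactly the amenable compact
Hopf algebras that are domains and whose Kac quotient is a torus.}
\end{itemize}
In the second statement, highest weights, finite generation, noetherianity
and polynomial growth all belong to the conclusion. Neither statement covers
undeformed simple factors or the Cremmer--Gervais quantum groups.

Earlier classifications of cosemisimple quantum groups take the fusion rules
as given. Kazhdan and Wenzl \cite{KW} found the tensor categories of type
$\SL(n)$, Ohn \cite{Oh1,Oh2} the quantum $\SL(3)$'s, and Neshveyev and
Yamashita \cite{NY2} the non-Kac compact quantum $\SU(n)$'s; see \cite{NY3}
for a survey. Classification under finiteness conditions alone is asked for
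in \cite[questions 10 and 28]{An}. Tomatsu \cite[lemma 4.10]{To} showed that
the Kac quotient of a standard deformation is a torus, and our second theorem
is a converse to this.

The closest earlier result is the characterization of quantized
\emph{enveloping} algebras by Andruskiewitsch and Schneider \cite{AS}, based
on work of Rosso \cite{Ro}. There the Hopf algebra is assumed to be pointed
and of finite Gelfand--Kirillov dimension, so skew-primitive elements are
available from the start. Here it is not even clear that $I\ne I^2$. Most of
our work goes into proving that $\A$ has polynomial growth and that
$\bigcap I^n=0$, after which their methods can be used.

In section \ref{DtoAsection}, we construct $\A_\D$. In section
\ref{cptsection}, we show that a compact $\A$ as above has a generic Cartan
torus. The key is a positive function on the simple comodules that is
superharmonic for all the matrices $N_W/\dim W$.

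In section \ref{shapesection}, we study the shape algebras of $\A$, as in
\cite{Oh1}. Far inside the cone of highest weights, the dimension of a simple
comodule is harmonic for a random walk on $P$, and Harnack's inequality gives
polynomial growth. In section \ref{cellsection}, we deduce a triangular
decomposition for a localization of $\A$, modelled on the one known for the
standard deformations \cite[ch.~9]{Jo}.

In section \ref{filtersection}, we find a Cartan matrix in $I/I^2$ and prove
that $\bigcap I^n=0$. This comes from a Nakayama lemma in the noetherian case
and from a contraction estimate in the compact case. Section
\ref{AtoDsection} extracts the QRD, section \ref{equivsection} assembles the
two theorems, and section \ref{outlooksection} lists what they leave open.

\section{Notations and conventions}

The ground field is $\C$, and $0\in\N$. Comodules are finite-dimensional and
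are viewed as left modules over the dual algebra $\A^*$. ``Noetherian'' means
left and right noetherian. For $w\in V$ and $\xi\in V^*$, the coefficient
$c_{\xi,w}\in\A$ is defined by $u(c_{\xi,w})=\xi(uw)$ for $u\in\A^*$. These
elements span $\Coeff(V)$, and
$c_{\xi,w}c_{\xi',w'}=c_{\xi\ot\xi',w\ot w'}$. The entries of $N_W$ are the
multiplicities $N_{W,X}^Z$ of $Z$ in $W\ot X$. They satisfy
$N_{W,X}^Z=N_{W^*,Z}^X$.

Given a torus, we write $t^\mu$ ($\mu\in P$) for the group-like basis of
$\OO(T)$ and $V^\mu$ for a weight space. An element $\chi\in T$ is a
homomorphism $P\to\C^\times$, and also a character of $\A$, acting on $V^\mu$
by $\chi(\mu)$. If $\xi\in(V^\mu)^*$ and $w\in V^{\mu'}$, then $c_{\xi,w}$
has \emph{biweight} $(\mu,\mu')$ and \emph{weight} $\mu-\mu'$, and
$\pi(c_{\xi,w})=\xi(w)t^\mu$. The biweight is an algebra grading, and
elements of nonzero weight lie in $I$.

On a connected Dynkin diagram of finite type, the equations
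$q_i^{a_{ij}}=q_j^{a_{ji}}$ imply that
\begin{equation}
\label{qd}
q_i=q^{d_i}
\end{equation}
for some $q$, where $d_i\in\{1,2,3\}$ and the matrix $(d_ia_{ij})$ is
symmetric and positive definite.

\section{From QRD's to Hopf algebras}
\label{DtoAsection}

Let $\D$ be a QRD. Define $K_i,\chi_i'\in T$ by
$K_i(\mu)=q_i^{\langle\mu,\al_i^\vee\rangle}$ and $\chi_i'=K_i\chi_i\inv$.
Let $\CC_\D$ be the category of finite-dimensional $P$-graded spaces with
operators $E_i$, $F_i$ of degrees $\al_i$, $-\al_i$ such that
\begin{equation}
\label{EF}
E_iF_j-\chi_i(\al_j)\inv F_jE_i=\de_{ij}(K_i-1).
\end{equation}
These are modules over a Hopf algebra generated by the group $T$ and by the
$E_i$, $F_i$, with
\begin{equation}
\label{coprod}
\Delta E_i=E_i\ot1+\chi_i\ot E_i,\qquad
\Delta F_i=F_i\ot1+\chi_i'\ot F_i.
\end{equation}
We define $\A_\D$ to be the Hopf algebra of their matrix coefficients.

\begin{prop}
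\label{ADprop}
The Hopf algebra $\A_\D$ is a quantum $G$, and the characters of its simple
comodules are given by Weyl's formula. It is an amenable noetherian domain
with Cartan torus $T$. If $\D$ is unitary, then $\A_\D$ is compact, with
$E_i^*=F_i$.
\end{prop}

\begin{proof}
By \eqref{qd}, we can choose square roots $v_i$ of the $q_i$ with
$v_i^{a_{ij}}=v_j^{a_{ji}}$. Let
$k_i(\mu)=v_i^{\langle\mu,\al_i^\vee\rangle}$.

Suppose first that $\chi_i=k_i$ (the standard case). Then $E_i$, $k_i$ and
$q_i\inv(v_i-v_i\inv)\inv k_i\inv F_i$ satisfy the Drinfeld--Jimbo
commutation relations. The quantum Serre relations follow on any
finite-dimensional module, by the rank one theory applied to the adjoint
action. Hence $\CC_\D$ is semisimple, with the same simple characters as $G$.
If all $v_i>1$, its objects have inner products with $E_i^*=F_i$. See
\cite[\S10.1]{CP} and \cite[ch.~I.6]{BG}. For $G$ simple and simply connected,
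$\A_\D$ satisfies the noetherianity criterion \cite[I.8.17]{BG}, by the proof
of \cite[I.8.18]{BG}. This criterion holds for tori and passes to tensor
products. For any $G$, the standard $\A_\D$ is the neutral component of such
a tensor product for a grading by a finite group, so it is noetherian.

In general, let $u_i=\chi_ik_i\inv$, so that
$u_i(\al_i)=u_i(\al_j)u_j(\al_i)=1$. Choose $z_j\in T$ with
$z_j(\al_i)=u_i(\al_j)$ for $i<j$ and $z_j(\al_i)=1$ for $i\ge j$. Then
\begin{equation}
\label{zrel}
z_j(\al_i)=u_i(\al_j)z_i(\al_j)\qquad\text{for all $i,j$.}
\end{equation}
It follows that $E_iz_i$ and $z_i\inv F_i$ satisfy the relations \eqref{EF} of
the standard case. So $\CC_\D$ is again semisimple with Weyl characters, and
$\A_\D$ is an amenable quantum $G$ with Cartan torus $T$. If $\D$ is unitary,
we take $v_i>1$ and $|z_i|=1$, and obtain inner products with $E_i^*=F_i$.
This condition is preserved by tensor products because $\chi_i'=\ol{\chi_i}$,
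so $\A_\D$ is compact.

By \eqref{zrel}, there is also a function $\varphi:P\times P\to\C^\times$ with
\[
\varphi(\mu+\al_i,\nu)\,z_i(\nu)=\varphi(\mu,\nu)
=\varphi(\mu,\nu+\al_i)\,(u_iz_i)(\mu).
\]
Multiplication by $\varphi(\mu,\nu)$ on $V^\mu\ot W^\nu$ identifies the tensor
product of $\CC_\D$ with the standard one. Thus products of elements of given
biweights in $\A_\D$ differ from the standard products by a fixed nonzero
scalar, and the two algebras have the same bigraded one-sided ideals. A
$\Z^n$-graded ring with the ascending chain condition on graded one-sided
ideals is noetherian \cite{CQ}, so $\A_\D$ is noetherian.

Finally, suppose that $ab=0$ with $a,b\ne0$. As $P\times P$ can be totally
ordered, we may take $a$, $b$ bihomogeneous. Each $E_i$ acts on the second
index of coefficients as a locally nilpotent twisted derivation. If $m,n$ are
maximal with $E_i^ma\ne0$ and $E_i^nb\ne0$, applying $E_i^{m+n}$ gives
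$(E_i^ma)(E_i^nb)=0$, because the $q_i$-binomial coefficients are nonzero. We
repeat this until all $E_i$ kill both factors, and do the same with the $F_i$
on the first index. Both factors are then multiples of coefficients between
highest weight vectors, so their product has nonzero counit. This is a
contradiction.
\end{proof}

\section{Highest weights in the compact case}
\label{cptsection}

In this section, $\A$ is an amenable compact Hopf algebra without zero
divisors, and its Kac quotient is a torus $\pi:\A\to\OO(T)$.

We recall some standard facts \cite[ch.~1 and \S2.2]{NT}. Comodules are taken
to be unitary, so their weight spaces are orthogonal. We write $c_{v,w}$ for
$c_{\xi,w}$ when $\xi=\langle\,\cdot\,,v\rangle$. There is a character $\rho$
of $\A$, acting positively on all comodules, such that
$S^2(c_{v,w})=c_{\rho\inv v,\rho w}$ and $d(V):=\tr_V\rho$ equals $d(V^*)$.
(It is the inverse of the $\rho$ of \cite{NT}.) It factors through $\pi$, so
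it acts on $V^\mu$ by $e^{s(\mu)}$ for an additive map $s:P\to\R$. We also
write $s(v)=s(\mu)$ for $v\in V^\mu$.

The Haar state $\omega$ defines an inner product $\omega(b^*a)$ on $\A$, for
which left multiplications are bounded. Coefficients of nonisomorphic simple
comodules are orthogonal, and for $V$ simple,
\begin{equation}
\label{schur}
\langle c_{v,w},c_{v',w'}\rangle
=d(V)\inv\langle\rho v',v\rangle\langle w,w'\rangle.
\end{equation}
If $X$ is simple and $\theta$ is a comodule endomorphism of $W\ot X$, then
\begin{equation}
\label{ptrace}
(\tr_W\ot1)\bigl((\rho\ot1)\theta\bigr)
=\frac{\tr_{W\ot X}(\rho\theta)}{d(X)}\,1_X.
\end{equation}

For $X$ simple, let $\tau(X)$ be the maximum of $s$ on the weights of $X$, and
let $X\tp$ be the sum of the weight spaces where it is attained. Let $B_X$ be
the span of the $c_{x,x'}$ with $x,x'\in X\tp$. On any comodule, let
$\Omega\ge0$ be the operator that multiplies a weight vector $v$ of a simple
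subcomodule $Z$ by $\tau(Z)-s(v)$.

\begin{lem}
\label{defect}
Let $W$ be a comodule and $\de>0$. There is a simple comodule $X$ such that
\[
\sum_f\bigl\langle(1-e^{-\Omega})(f\ot x),f\ot x\bigr\rangle\le\de
\]
for every unit vector $x\in X\tp$, where $f$ runs over an orthonormal weight
basis of $W$.
\end{lem}

\begin{proof}
All terms are nonnegative, so we may enlarge $W$ and assume $W\simeq W^*$.
Then $N_W$ is symmetric. Put $g(X)=d(X)e^{-\tau(X)}$. We have
$e^{-\Omega}=\rho\theta$, where $\theta$ acts by $e^{-\tau(Z)}$ on the
$Z$-isotypic part. By \eqref{ptrace}, the sum in the statement is
\[
\dim W-\sum_ZN_{W,X}^Z\,\frac{g(Z)}{g(X)},
\]
whatever the choice of $x$. If this exceeded $\de$ for all $X$, the Schur test
with the positive function $g$ would give $\|N_W\|\le\dim W-\de$,
contradicting amenability.
\end{proof}

The next two proofs use the following remark. Let
$\iota_1,\dots,\iota_n:Z\to Y$ be isometric morphisms with orthogonal ranges
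spanning the $Z$-isotypic part of a comodule $Y$. For $v,w\in Y$, the
component of $c_{v,w}$ in $\Coeff(Z)$ is $\sum_jc_{\iota_j^*v,\iota_j^*w}$,
and
\begin{equation}
\label{coiso}
n^{-1/2}\sum_j\ol{\iota_j^*}\ot\iota_j^*:\ol Y\ot Y\to\ol Z\ot Z
\quad\text{is a coisometry.}
\end{equation}

\begin{lem}
\label{small}
Given $b_1,\dots,b_m\in I$ and $\eta>0$, there is a simple comodule $X$ such
that $\|b_ja\|\le\eta\|a\|$ for all $j$ and all $a\in B_X$.
\end{lem}

\begin{proof}
The eigenspaces of $S^2$ grade $\A$. The left ideal generated by those with
eigenvalue $\ne1$ is therefore two-sided, and so equals $I$. As left
multiplications are bounded, we may assume that each $b_j$ has the form
$b=c_{f,f'}$, where $f,f'$ belong to an orthonormal weight basis of a single
comodule $W$ and $s(f)\ne s(f')$. Take $X$ as in lemma \ref{defect}.

Say $s(f)<s(f')$; the other case is the same with the two indices exchanged.
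Let $p$ be the projection of $W\ot X$ onto the sum of its simple subcomodules
$Z$ with $\tau(Z)\ge\tau(X)+s(f')$. For $x,x'\in X\tp$, the vector $f'\ot x'$
is fixed by $p$, so
\[
b\,c_{x,x'}=c_{p(f\ot x),\,f'\ot x'}.
\]
On $p(f\ot x)$ we have $\Omega\ge s(f')-s(f)$. Hence the operator
$x\mapsto p(f\ot x)$ on $X\tp$ has squared norm at most
$\de/(1-e^{s(f)-s(f')})$.

If $Z$ occurs in $W\ot X$, then $X$ occurs in $W^*\ot Z$. So
$d(Z)\ge d(X)/d(W)$, and $N_{W,X}^Z\le d(W)^2$. Now \eqref{schur} and
\eqref{coiso} give
\[
\|ba\|^2\le d(W)^3e^{s(f)}\,\frac{\de}{1-e^{s(f)-s(f')}}\,\|a\|^2
\qquad(a\in B_X),
\]
and it suffices to take $\de$ small.
\end{proof}

\begin{prop}
\label{cptCartan}
The torus $T$ is a generic Cartan torus, for the map $s$ above.
\end{prop}

\begin{proof}
The space $I/I^2$ is generated over $\OO(T)$ by eigenvectors of $S^2$ with
positive eigenvalues $\ne1$, so $T$ is generic.

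Let $V_1,\dots,V_k$ be nonisomorphic simple comodules and let $X$ be simple.
Consider the multiplication
\[
m:\Bigl(\bigoplus_j\Coeff(V_j)\Bigr)\ot\Coeff(X)\to\A.
\]
By \eqref{schur} and \eqref{coiso}, $mm^*$ acts on $\Coeff(Z)$ by the scalar
$\sum_jN_{V_j,X}^Z\,d(V_j)d(X)/d(Z)$, which is $0$ or $\ge1$. So the nonzero
singular values of $m$ are $\ge1$. The same holds on each biweight space,
since $m$ preserves the orthogonal decomposition by biweights.

Order $P$ first by $s$ and then by a total group order on $\ker s$. Using the
opposite order on $\ker s$ gives a second total order on $P$. Let $\mu^+(V)$
and $\mu^-(V)$ be the largest weights of a simple comodule $V$ for these two
orders. Let $C_V\subset B_V$ be the part of $\Coeff(V)$ of biweight
$(\mu^+(V),\mu^-(V))$. Then $C_V\ot C_X$ is a full biweight space of
$\Coeff(V)\ot\Coeff(X)$. If $\mu^+(V)\ne\mu^-(V)$, then $C_V\subset I$, and
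lemma \ref{small} provides an $X$ for which $m$ has norm $<1$ on this space.
Then $C_VC_X=0$, which is impossible in a domain. Hence $V\tp$ is a single
weight space for every simple $V$.

Now suppose that $V_1\tp,\dots,V_k\tp$ all have the same weight, and let
$B=\bigoplus B_{V_j}$. Then $B\cap I$ has codimension one in $B$, and
$B\ot B_X$ is a full biweight space. Choose $X$ so that $m$ has norm $<1$ on
$(B\cap I)\ot B_X$. The restriction of $m$ to $B\ot B_X$ then has at most
$\dim B_X$ singular values $\ge1$, so $\dim BB_X\le\dim B_X$. Therefore
multiplication by any nonzero $b\in B$ is a bijection $B_X\to BB_X$. But a
pencil of square complex matrices contains a singular one. So $\dim B=1$,
which is the Cartan property.
\end{proof}

\section{The shape algebras and dimensions}
\label{shapesection}

In sections \ref{shapesection}--\ref{AtoDsection}, $\A$ is an amenable
cosemisimple Hopf algebra without zero divisors, and $T$ is a Cartan torus.

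Let $\La\subset P$ be the set of highest weights and $V_\nu$ ($\nu\in\La$) the
simple comodules. Choose $x_\nu\in V_\nu^\nu$ and $\xi_\nu\in(V_\nu^\nu)^*$
with $\xi_\nu(x_\nu)=1$. Elements of $V_\nu^{\nu-\be}$ and of its dual are
said to have \emph{depth} $s(\be)$.

In $V_\mu\ot V_\nu$, the maximum of $s$ is attained only on the line of
$x_\mu\ot x_\nu$. So $\La$ is a monoid, and $V_{\mu+\nu}$ is a summand of
$V_\mu\ot V_\nu$ in a unique way that identifies $x_{\mu+\nu}$ with
$x_\mu\ot x_\nu$. The projection and the transpose of the inclusion define
products on the \emph{shape algebras} $\M=\bigoplus V_\nu$ and
$\M'=\bigoplus V_\nu^*$. For coefficients of $V_\mu$ and $V_\nu$, we have
\begin{equation}
\label{leading}
c_{\xi,w}\,c_{\xi',w'}\in c_{\xi\xi',ww'}
+\sum_{s(\ka)<s(\mu+\nu)}\Coeff(V_\ka).
\end{equation}
The lower terms vanish if $\xi\ot\xi'=\xi_\mu\ot\xi_\nu$ or if
$w\ot w'=x_\mu\ot x_\nu$. Hence $w\mapsto c_{\xi_\nu,w}$ and
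$\xi\mapsto c_{\xi,x_\nu}$ identify $\M$ and $\M'$ with subalgebras of $\A$.
In particular they are domains. Both $x_\nu$ and $\xi_\nu$ are identified with
$a_\nu:=c_{\xi_\nu,x_\nu}$, and $a_\mu a_\nu=a_{\mu+\nu}$.

Choose $\la_1,\dots,\la_m\in\La$ generating the group $P_0=\Z\La$, and put
$\la=\sum\la_j$. Write $\mu\preceq\nu$ if $\nu-\mu\in\La$. Every element of
$P_0$ lies between $-n\la$ and $n\la$ for some $n$. We write $\nu\gg0$ to mean
that $\nu\succeq n\la$ with $n$ large enough. Put
\[
h_\nu=\sum_\be(\dim V_\nu^{\nu-\be})\,t^{-\be}.
\]
Multiplication by any $x_\ka$ is injective, so the coefficients of $h_\nu$ are
nondecreasing in $\nu$. Let $\be_1,\dots,\be_\ell$ be the nonzero $\be$
occurring in $h_\la$, and fix $\ga>0$ with $s(\be_j)\ge\ga$ for all $j$. As
$V_{n\la}$ is a quotient of $V_\la^{\ot n}$, every $\be$ occurring in some
$h_\nu$ is a sum of $\be_j$'s. Only finitely many such sums have depth below a
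given bound.

\begin{lem}
\label{stablerule}
For every comodule $W$, there is a finitely supported function
$n_W:P_0\to\N$ such that
\begin{equation}
\label{CG}
W\ot V_\nu\simeq\bigoplus_\mu n_W(\mu)\,V_{\nu+\mu}\qquad(\nu\gg0).
\end{equation}
Moreover, $n_{W^*}(\mu)=n_W(-\mu)$ and $\sum_\mu n_W(\mu)=\dim W$.
\end{lem}

\begin{proof}
A nonzero morphism $f:V_\ka\to W\ot V_\nu$ gives a morphism
\[
V_{\ka+\nu'}\to V_\ka\ot V_{\nu'}\to W\ot V_\nu\ot V_{\nu'}
\to W\ot V_{\nu+\nu'}
\]
that sends $x_{\ka+\nu'}$ to $f(x_\ka)x_{\nu'}\ne0$. So the multiplicity of
$V_{\nu+\mu}$ in $W\ot V_\nu$ is nondecreasing in $\nu$. Every simple summand
of $W\ot V_\nu$ has dimension at least $\dim V_\nu/\dim W$, so there are at
most $(\dim W)^2$ summands. The multiplicities therefore stabilize, which
gives \eqref{CG}. The symmetry follows from $N_{W,X}^Z=N_{W^*,Z}^X$.

The matrix $N_W$ is bounded entrywise by convolution with $n_W$ on
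$\ell^2(P_0)$, and the two agree on functions supported in the region
$\nu\gg0$. Any finite set can be translated into this region. So they have the
same norm, namely $\sum n_W(\mu)$. By amenability, this is $\dim W$.
\end{proof}

We use Harnack's inequality in the following form \cite[thm~6.3.9]{LL}. Fix a
symmetric probability measure on $\Z^r$ with finite generating support, a
connected open set $O\subset\R^r$ and a compact set $K\subset O$. There is a
constant $C$ such that, for all large $n$, every $f:\Z^r\to[0,\infty)$ that is
harmonic on $nO\cap\Z^r$ satisfies $f(x)\le Cf(y)$ for $x,y\in nK\cap\Z^r$.

\begin{prop}
\label{growth}
The dimension of $V_{n\la}$ is bounded by a polynomial in $n$. We have
$n_W(\mu)=\dim W^\mu$ and $P_0=P$, and $\A$ has finite Gelfand--Kirillov
dimension.
\end{prop}

\begin{proof}
For $W=\bigoplus(V_{\la_j}\oplus V_{\la_j}^*)$, the function $n_W/\dim W$ is a
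symmetric probability measure whose support generates $P_0$. By \eqref{CG},
the function $f(\nu)=\dim V_\nu$, extended by zero outside $\La$, is harmonic
for $\nu\gg0$. Let
\[
O=\Bigl\{\sum r_j\la_j\Bigm|\tfrac12<r_j<3\Bigr\},\qquad K=\{\la,2\la\}.
\]
A lattice point $\sum r_j\la_j$ differs from $\sum\lfloor r_j\rfloor\la_j$ by
an element of a fixed finite set. So for large $n$, all lattice points of $nO$
are $\gg0$, and Harnack's inequality gives $f(2n\la)\le Cf(n\la)$. Since
$f(n\la)$ is nondecreasing, $f(n\la)=O(n^D)$ for some $D$.

Now let $W$ be arbitrary. Let $s':P\to\R$ be additive and positive on all
$\be_j$; such maps form a nonempty open set. Write $h_\nu(s')$ for the value of
$h_\nu$ at $t^\mu=e^{s'(\mu)}$. It lies between $1$ and $\dim V_\nu$, and is
nondecreasing in $\nu$. Taking characters in \eqref{CG} gives
\[
\sum_\mu(\dim W^\mu)\,e^{s'(\mu)}
=\sum_\mu n_W(\mu)\,e^{s'(\mu)}\,\frac{h_{n\la+\mu}(s')}{h_{n\la}(s')}
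\]
for large $n$. Choose $N$ so that $-N\la\preceq\mu\preceq N\la$ on the support
of $n_W$. By the polynomial bound, $h_{(n+N)\la}(s')/h_{(n-N)\la}(s')$ tends to
$1$ along a subsequence, and then so do all the ratios on the right. As $s'$
varies in an open set, we get $n_W(\mu)=\dim W^\mu$. Every element of $P$ is a
weight of some comodule, so $P_0=P$.

The highest weight of a simple summand of $W^{\ot n}$ is a sum of $n$ weights
of $W$. There are $O(n^r)$ such sums, where $r$ is the rank of $P$, and each
is $\preceq nN\la$. So $\dim\Coeff(W^{\ot n})=O(n^{r+2D})$ for every $W$.
\end{proof}

\begin{prop}
\label{stable}
There is an integer $C$ such that, for every $k\in\N$, the terms of depth
$\le k$ in $h_\nu$ do not depend on $\nu\succeq C(k+1)\la$. In particular,
$h_\nu(s)$ is bounded.
\end{prop}

\begin{proof}
Apply \eqref{CG} and proposition \ref{growth} to $W=V_\la$. For some $n_0$ and
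all $\nu\succeq n_0\la$, we get
\[
h_{\nu+\la}-h_\nu=-\sum_j(\dim V_\la^{\la-\be_j})\,t^{-\be_j}
(h_{\nu+\la-\be_j}-h_\nu).
\]
Choose $N$ with $\la-\be_j\succeq-N\la$ for all $j$. We claim that the terms
of depth $<i\ga$ in $h_\nu$ are constant for $\nu\succeq(n_0+iN)\la$. For
$i=0$ there is nothing to prove. If the claim holds for $i$, the formula shows
that $h_{\nu+\la}$ and $h_\nu$ agree in depth $<(i+1)\ga$ whenever
$\nu\succeq(n_0+(i+1)N)\la$. The coefficients are monotone and the sequence
$\nu+n\la$ is cofinal, so the claim holds for $i+1$.

Finally, $h_\nu(s)\le\sum_{k\ge0}e^{-k}\dim V_{C(k+2)\la}$, which is finite by
proposition \ref{growth}.
\end{proof}

\section{The big cell}
\label{cellsection}

A domain of finite Gelfand--Kirillov dimension is an Ore domain
\cite[ch.~4]{KL}, so $\A$ has a skew field of fractions. In it,
$\nu\mapsto a_\nu$ extends to a group homomorphism on $P$. Let $L_0$ be the
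span of the $a_\mu$, $\mu\in P$, and put
\[
L=\bigcup_{\nu\in\La}a_\nu\inv\A.
\]
By proposition \ref{stable}, for fixed $\be$ and $\nu\gg0$, multiplication by
$x_\ka$ on either side is a bijection
$V_\nu^{\nu-\be}\to V_{\nu+\ka}^{\nu+\ka-\be}$. The same holds in $\M'$. Hence
the finite-dimensional spaces
\[
H_\be=a_\nu\inv V_\nu^{\nu-\be},\qquad
H'_\be=a_\nu\inv(V_\nu^{\nu-\be})^*\qquad(\nu\gg0)
\]
do not depend on $\nu$, and are stable under conjugation by all $a_\mu$. Their
biweights are $(0,-\be)$ and $(-\be,0)$. The sums $H=\bigoplus H_\be$ and
$H'=\bigoplus H'_\be$ are algebras with $H_0=H'_0=\C$. We denote their
augmentation ideals by $H_+$ and $H'_+$.

Let $\sig(b)=a_\la\inv ba_\la$. For $w_1,\dots,w_n\in V_\la$, we have
\begin{equation}
\label{words}
a_\la^{-n}w_1\cdots w_n
=\sig^{n-1}(a_\la\inv w_1)\,\sig^{n-2}(a_\la\inv w_2)\cdots(a_\la\inv w_n).
\end{equation}
These elements span $H$, so $H$ is generated by
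$H_{\be_1},\dots,H_{\be_\ell}$. The same applies to $H'$.

\begin{prop}
\label{triangular}
The space $L$ is the left and right Ore localization of $\A$ at the elements
$a_\nu$. The action of $P$ on $L$ by conjugation is locally finite, and the
multiplication $H'\ot L_0\ot H\to L$ is bijective.
\end{prop}

\begin{proof}
Fix $\mu,\mu'\in P$ and $k\ge0$. For $\nu\in\La$, let $Y(\nu)$ be the span of
those coefficients $c_{\xi,w}$ of simple comodules that have biweight
$(\mu+\nu,\mu'+\nu)$ and for which the depths of $\xi$ and $w$ add up to at
most $k$. It is the direct sum of the blocks
\begin{equation}
\label{blocks}
(V_\ka^{\ka-\be})^*\ot V_\ka^{\ka-\be'},\qquad
\ka=\mu+\nu+\be=\mu'+\nu+\be',\quad s(\be+\be')\le k.
\end{equation}
By proposition \ref{stable}, its dimension is constant for $\nu\gg0$. By
\eqref{leading}, both $a_{\nu'}Y(\nu)$ and $Y(\nu)a_{\nu'}$ lie in
$Y(\nu+\nu')$, so for $\nu\gg0$ they are equal to it. Hence
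$Y=a_\nu\inv Y(\nu)=Y(\nu)a_\nu\inv$ is independent of $\nu\gg0$ and stable
under conjugation. These finite-dimensional spaces $Y$ span $L$, which proves
the first two assertions.

For each block \eqref{blocks}, write $\ka=\ka_1+\ka_2$ with
$\ka_1,\ka_2\gg0$. Then
\[
a_\nu\,H'_\be\,a_{\mu+\be}\,H_{\be'}
=(V_{\ka_1}^{\ka_1-\be})^*\cdot V_{\ka_2}^{\ka_2-\be'}.
\]
By \eqref{leading}, the product on the right is given, up to terms of smaller
total depth, by $\xi\ot w\mapsto c_{\xi\xi_{\ka_2},\,x_{\ka_1}w}$. This is a
bijection onto the block. So the multiplication
$\bigoplus H'_\be\ot\C a_{\mu+\be}\ot H_{\be'}\to Y$ is triangular with
bijective diagonal blocks, and is therefore bijective.
\end{proof}

Since $a_\nu$ is invertible modulo $I$, it is invertible modulo $I^n$. So the
projection $\A\to\A/I^n$ extends to $L$, with kernel $LI^n$. Writing
$I_L=LI$, we obtain $L/I_L^n=\A/I^n$. Also $\pi(a_\mu)=t^\mu$, so proposition
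\ref{triangular} gives
\begin{equation}
\label{Idecomp}
I_L=H'_+L_0+LH_+=H'_+L+L_0H_+.
\end{equation}
In particular, $I/I^2$ is generated over $\OO(T)$ by the images of
$H_+/H_+^2$ and $H'_+/(H'_+)^2$.

\section{Filtration of $\A$ by the powers of $I$}
\label{filtersection}

In this section and the next, we also assume that $T$ is generic.

The graded algebra $\G=\bigoplus I^n/I^{n+1}$ is a Hopf algebra with
$\G_0=\OO(T)$. Let $R=\bigoplus R_n$ be the span of its elements of biweights
$(\be,0)$, $\be\in P$. Then $\G=R\ot\OO(T)$, the algebra $R$ is generated by
$R_1$, and $\dim R_1<\infty$ by section \ref{cellsection}. As usual
\cite[\S1]{AS}, $R$ is a braided Hopf algebra, with braiding
$y\ot z\mapsto t^\be zt^{-\be}\ot y$ for $y$ of weight $\be$. Such a $y$ is
primitive in $R$ if and only if $\Delta y=y\ot1+t^\be\ot y$ in $\G$. This holds
for $y\in R_1$, and it implies
\begin{equation}
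\label{twist}
S^2(y)=t^{-\be}yt^\be.
\end{equation}

We say that an element of $L$ or of $\G$ has \emph{type}
$(\be,\chi)\in P\times T$ if it has weight $\be$ and is a generalized
eigenvector, with eigenvalue $\chi(\mu)$, for every conjugation
$b\mapsto a_\mu ba_\mu\inv$. By proposition \ref{triangular}, the type defines
algebra gradings on $L$ and $\G$, and the ideals $I_L^n$ are homogeneous.

We need two known facts on a diagonal braiding
$y_j\ot y_k\mapsto p_{jk}\,y_k\ot y_j$ of a finite-dimensional space whose
Nichols algebra has finite Gelfand--Kirillov dimension.
\begin{itemize}
\item[(N1)] If $p_{jj}$ is not a root of unity and $k\ne j$, then
$p_{jk}p_{kj}=p_{jj}^{a_{jk}}$ for an integer $a_{jk}\le0$. This is due to
Rosso \cite{Ro}; see \cite[lemma 2.1(e) and thm~2.11]{AS}.
\item[(N2)] If no $p_{jj}$ is a root of unity, then $(a_{jk})$, with
$a_{jj}=2$, is a Cartan matrix of finite type. See \cite[thm~21]{Ro} and
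\cite[thm~2.13]{AS} for positive $p_{jj}$, and \cite{AA} in general.
\end{itemize}

\begin{lem}
\label{nichols}
Let $Y\subset R$ be a finite-dimensional space of primitive elements, graded
by degree and by weight, and stable under conjugation. Let $(\be_j,\chi_j)$ be
its types, listed with multiplicity. Then \textup{(N1)} and \textup{(N2)} apply
to $p_{jk}=\chi_k(\be_j)$.
\end{lem}

\begin{proof}
If $\tilde Y\subset\A$ is spanned by lifts of a homogeneous basis of $Y$, then
$\dim Y^n\le\dim\tilde Y^n$, which is polynomially bounded. The multiplication
$Y^{\ot n}\to R$ followed by the iterated reduced coproduct is the quantum
symmetrizer of $Y^{\ot n}$. So this symmetrizer has rank at most $\dim Y^n$.

Choose a complete flag of $Y$ by subspaces that are graded by weight and
stable under conjugation. The braiding respects the induced filtrations, and
the associated graded braiding is diagonal with matrix $(p_{jk})$. Passing to
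the associated graded does not increase the rank of the symmetrizer. The rank
obtained is the dimension of the Nichols algebra of $(p_{jk})$ in degree $n$.
\end{proof}

The last assertion of the next proposition follows the idea of
\cite[\S5]{AS}.

\begin{prop}
\label{types}
The space $R_1$ has a basis $(y_i)_{i\in\Sigma}$ of eigenvectors for
conjugation, whose types $(\al_i,\chi_i)$ are linearly independent over $\Z$.
No $q_i=\chi_i(\al_i)$ is a root of unity, and
\[
[i,j]:=\chi_i(\al_j)\chi_j(\al_i)=q_i^{a_{ij}}
\]
for a Cartan matrix $(a_{ij})_{i,j\in\Sigma}$ of finite type. There is no
nonzero primitive element in $R_n$ for $n\ge2$.
\end{prop}

\begin{proof}
List the types of $R_1$ with multiplicity. By \eqref{twist}, $q_i\inv$ is an
eigenvalue of $S^2$ on $I/I^2$, so it is not a root of unity. Lemma
\ref{nichols} gives the Cartan matrix. If
$(\be,\chi)=\sum_jb_j(\al_j,\chi_j)$ with $b_j\in\Z$, then
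\begin{equation}
\label{pairing}
\chi(\al_i)\chi_i(\be)=q_i^{\sum_ja_{ij}b_j}.
\end{equation}
As $(a_{ij})$ is invertible, the types are linearly independent. In particular
they are distinct, so conjugation is diagonalizable on $R_1$.

If $R_n$ has nonzero primitive elements for some $n\ge2$, one of them, say $z$,
is an eigenvector with a weight. Its type is $\sum b_j(\al_j,\chi_j)$ with
$b_j\ge0$ and $\sum b_j=n$. Applying (N1) to $\C y_i\oplus\C z$ and using
\eqref{pairing}, we get $\sum_ja_{ij}b_j\le0$ for all $i$. Then
$\sum d_ia_{ij}b_ib_j\le0$, contradicting positive definiteness.
\end{proof}

\begin{prop}
\label{krull}
If $\A$ is noetherian, or if $\A$ and $T$ are as in section \ref{cptsection},
then $\bigcap_nI^n=0$.
\end{prop}

\begin{proof}
Let $J=\bigcap I_L^n$. We show that $J=0$.

\emph{First case: $\A$ is noetherian.} Then $L$ is noetherian too.

{\bf Claim A.} \emph{$J=I_LJ+JI_L$.}

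An element of $I_L\setminus J$ that has a type has a nonzero image in some
$\G_m$ with $m\ge1$. Its type is then a sum of $m$ of the $(\al_i,\chi_i)$. So
for $n\ge2$, the ideal $I_L^n$ is spanned, modulo $I_LJ+JI_L$, by elements
whose types are sums of at least $n$ of the $(\al_i,\chi_i)$. By linear
independence, a given type has this form for only finitely many $n$. The claim
follows, since $J$ is homogeneous and lies in every $I_L^n$.

Now grade $L$ by $\R$, giving degree $s(\be)$ to elements of weight $\be$.
Then $H_+$ lives in degrees $\ge\ga$, $L_0$ in degree $0$, and $H'_+$ in
degrees $\le-\ga$.

{\bf Claim B.} \emph{If $X\ne0$ is a finitely generated graded left
$L$-module with degrees bounded above, then $I_LX\ne X$. If $X\ne0$ is a
finitely generated graded right module with degrees bounded below, then
$XI_L\ne X$.}

In the left case, we may pass to a quotient and assume that $X$ is graded
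simple. There is a homogeneous $v\ne0$ with $H_+v=0$, and $X=Lv$. By
\eqref{Idecomp}, $I_LX=I_Lv=H'_+L_0v$, which lies in degrees smaller than that
of $v$. The right case is the same, with $vH'_+=0$.

Suppose that $J\ne0$. By proposition \ref{triangular}, $\bigcap LH_+^n=0$, so
the finitely generated left module $J/JH_+$ is nonzero. Write
$J=\sum g_jL$ with finitely many homogeneous $g_j$. Then $J/JH_+$ is spanned by
the $g_jH'L_0$, so its degrees are bounded above. Claim B gives $J/I_LJ\ne0$.
This space is finitely generated over $L_0$ on the left, so it has only
finitely many degrees. It is also a finitely generated right $L$-module. Claim
B now gives $J\ne I_LJ+JI_L$, contradicting claim A.

\emph{Second case: $\A$ is compact.} We use the map $s$ of section
\ref{cptsection} and take the $x_\nu$ to be unit vectors. Norms below are those
of the Hilbert spaces $V_\nu$. The multiplication
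$V_\la^{\ot n}\to V_{n\la}$ is then a coisometry. We have
$d(V_\nu)=e^{s(\nu)}h_\nu(s)$. Formula \eqref{ptrace}, applied to the
projection of $V_\la\ot V_{n\la}$ onto $V_{(n+1)\la}$, gives
\[
\sum_fe^{s(f)-s(\la)}\,\|fx_{n\la}\|^2=\frac{h_{(n+1)\la}(s)}{h_{n\la}(s)},
\]
where $f$ runs over an orthonormal weight basis of $V_\la$. The term
$f=x_\la$ equals $1$, and $h_{n\la}(s)$ is nondecreasing and bounded by
proposition \ref{stable}. Hence
\begin{equation}
\label{summable}
\sum_n\|fx_{n\la}\|^2<\infty\qquad\text{for all $f\in V_\la$ orthogonal to
$x_\la$.}
\end{equation}

Let $\zeta$ be an eigenvalue of $\sig$ on the finite-dimensional space
$H_+/H_+^2$. Choose a linear form $\psi\ne0$ on $H$ that kills $1$ and $H_+^2$
and satisfies $\psi\sig=\zeta\psi$. Define $\psi_n$ on $V_{n\la}$ by
$\psi_n(w)=\psi(a_\la^{-n}w)$. By \eqref{words}, $\psi_n$ vanishes on a product
of $n$ basis vectors unless exactly one of them differs from $x_\la$, and
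\[
\psi_n(x_\la^{n-1-j}fx_\la^j)=\zeta^j\psi_1(f).
\]
So $\psi_1\ne0$ and $\|\psi_n\|^2=\|\psi_1\|^2\sum_{j<n}|\zeta|^{2j}$. Take a
unit vector $f\perp x_\la$ with $|\psi_1(f)|=\|\psi_1\|$. Then
\[
\|fx_{(n-1)\la}\|^2\ge\frac{|\psi_n(fx_{(n-1)\la})|^2}{\|\psi_n\|^2}
=\frac{|\zeta|^{2(n-1)}}{\sum_{j<n}|\zeta|^{2j}}.
\]
If $|\zeta|\ge1$, this is at least $1/n$, contradicting \eqref{summable}.

Hence there is $r<1$ such that all eigenvalues of $\sig$ on $H_+$ have modulus
$\le r$. The algebra $\M'$ is the complex conjugate of $\M$, so the same holds
on $H'_+$. By proposition \ref{triangular}, it holds on $I_L$. The eigenvalues
on $I_L^n$ then have modulus $\le r^n$. As $\sig$ is invertible and locally
finite, $J=0$.
\end{proof}

\section{From Hopf algebras to QRD's}
\label{AtoDsection}

We now assume in addition that $\bigcap I^n=0$.

For $\chi\in T$, a \emph{$\chi$-derivation} is a form $D\in\A^*$ with
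$D(ab)=D(a)\eps(b)+\chi(a)D(b)$, that is, $\Delta D=D\ot1+\chi\ot D$. It
vanishes on $I^2$. It has \emph{weight} $\be$ if it kills all elements of
weight $\ne\be$, and it then maps $V^\mu$ to $V^{\mu+\be}$ in every comodule.

\begin{lem}
\label{derivations}
For each $i\in\Sigma$, there is a nonzero $\chi_i$-derivation $E_i$ of weight
$\al_i$. Up to scalars, these are the only $\chi$-derivations of nonzero
weight, as $\chi$ runs over $T$. If $\chi\ne1$, a $\chi$-derivation of weight
zero is a multiple of $\chi-1$.
\end{lem}

\begin{proof}
Since $q_i\ne1$, no $\al_i$ is zero. So the part of weight zero in $\A/I^2$
maps isomorphically onto $\OO(T)$. Thus $\A/I^2$ has a basis $t^\mu$,
$y_it^\mu$, with $t^\mu y_i=\chi_i(\mu)y_it^\mu$ and $y_iy_j=0$. Define
$E_i(t^\mu)=0$ and $E_i(y_jt^\mu)=\de_{ij}$; this is a $\chi_i$-derivation.

Any $\chi$-derivation satisfies $D(y_it^\mu)=D(y_i)$ and
$D(t^\mu y_i)=\chi(\mu)D(y_i)$. So $D(y_i)=0$ unless $\chi=\chi_i$, which gives
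the second assertion. If $D$ has weight zero, it factors through the
commutative algebra $\OO(T)$. Then $D(ab)=D(ba)$ reads
$D(a)(\chi-\eps)(b)=D(b)(\chi-\eps)(a)$, which gives the third.
\end{proof}

Let $U\subset\A^*$ be the Hopf algebra generated by $T$ and the $E_i$.

\begin{prop}
\label{dense}
The algebra $U$ separates the elements of $\A$. Hence $U$-submodules of
comodules are subcomodules, and $U$-linear maps between comodules are comodule
morphisms.
\end{prop}

\begin{proof}
The annihilator $J$ of $U$ is a bigraded ideal and a coideal. The elements
$\chi$ and $E_i\chi$ ($\chi\in T$) separate $\A/I^2$, so $J\subset I^2$.
Suppose that $J\ne0$, and let $n\ge2$ be maximal with $J\subset I^n$. The image
of $J$ in $\G_n$ is a nonzero bigraded $\OO(T)$-bimodule, so it contains a
nonzero element $z\in R_n$. As $\Delta J\subset I^n\ot\A+\A\ot I^n$, the
element $\Delta z$ has no component in $\G_m\ot\G_{n-m}$ for $0<m<n$. So $z$ is
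primitive, contradicting proposition \ref{types}.
\end{proof}

Let $C$ be a connected component of the Dynkin diagram on $\Sigma$. The $\al_i$
with $i\in C$ are linearly independent. Indeed, an integral relation
$\sum b_i\al_i=0$ gives
\[
1=\prod_{i,j\in C}[i,j]^{b_ib_j}=q^{\sum d_ia_{ij}b_ib_j}
\]
by \eqref{qd}, and so $b=0$.

If $i$ and $j$ lie in different components, then $[i,j]=1$, and a direct
computation shows that
\[
Z_{ij}=E_iE_j-\chi_i(\al_j)E_jE_i
\]
is a $\chi_i\chi_j$-derivation of weight $\al_i+\al_j$. We call $i$ and $j$
\emph{linked} if $Z_{ij}\ne0$; this is a symmetric relation. Suppose that they
are linked. By lemma \ref{derivations} and the independence of the types,
$\al_j=-\al_i$. Then $[i,j]=1$ gives $q_j=q_i\inv$, so
$(\chi_i\chi_j)(\al_i)=q_i^2\ne1$. Hence $Z_{ij}$ is a nonzero multiple of
$\chi_i\chi_j-1$.

That complete reducibility should force all vertices to be linked is an idea
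from \cite{ARS}.

\begin{lem}
\label{linked}
Every $i\in\Sigma$ is linked to exactly one $i'\in\Sigma$.
\end{lem}

\begin{proof}
If $i$ were linked to two indices $j\ne k$, we would have $\al_j=\al_k$ and
$q_j=q_k$. Then $[j,k]=q_j^2$, contradicting $a_{jk}\le0$.

Suppose that $i$ is not linked to any index, and let $C$ be its component. Let
$U_C$ be the algebra generated by the $E_j$ with $j\in C$, and let
$Y=\operatorname{ad}(U_C)E_i$, for the adjoint action of $U$ on itself. This
space is stable under $\operatorname{ad}T$. For $k\notin C$ we have
$\operatorname{ad}(E_k)E_i=Z_{ki}=0$, and each $Z_{kj}$ with $j\in C$ lies in
the span of $T$. By induction on the length of monomials in $U_C$, the space
$Y$ is stable under $\operatorname{ad}E_k$. So it is stable under
$\operatorname{ad}U$.

It follows that the vectors of $V_\nu$ killed by $Y$ form a $U$-submodule. This
submodule is nonzero: $Y$ lies in the augmentation ideal of $U_C$, and some
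nonzero vector is killed by all $E_j$, $j\in C$, because their weights are
linearly independent. By proposition \ref{dense}, $Y$ kills every $V_\nu$. So
$E_i=0$, a contradiction.
\end{proof}

\begin{prop}
\label{AisAD}
There is a QRD $\D$ such that $\A\simeq\A_\D$.
\end{prop}

\begin{proof}
Put $K_i=\chi_i\chi_{i'}$, and let $F_i$ be the multiple of $E_{i'}$ for which
$E_iF_i-q_i\inv F_iE_i=K_i-1$. If $v\ne0$ has weight $\mu$ and $E_iv=0$, then
induction gives
\[
E_iF_i^{n+1}v=(1+q_i\inv+\dots+q_i^{-n})\bigl(K_i(\mu)q_i^{-n}-1\bigr)F_i^nv.
\]
Taking the largest $n$ with $F_i^nv\ne0$, we get $K_i(\mu)=q_i^n$. Every
element of $P$ differs from such a $\mu$ by a multiple of $\al_i$, and
$K_i(\al_i)=q_i^2$. So there is an integral linear form $\al_i^\vee$ on $P$
with $K_i(\mu)=q_i^{\langle\mu,\al_i^\vee\rangle}$ for all $\mu$. For every
$j\in\Sigma$, we have
\begin{equation}
\label{coroot}
q_i^{\langle\al_j,\al_i^\vee\rangle}=K_i(\al_j)=[i,j]\,[i',j].
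\end{equation}

Let $i,j$ lie in the same component. Neither $i'$ nor $j'$ lies in it, so
\eqref{coroot} gives $\langle\al_j,\al_i^\vee\rangle=a_{ij}$. Applied to $j'$,
it gives $[i',j']=q_i^{-a_{ij}}$, that is, $a_{i'j'}=a_{ij}$. So the involution
$i\mapsto i'$ permutes the components, and it fixes none of them. Choose one
component from each pair, and let $\Pi$ be their union.

By \eqref{coroot}, $\langle\al_j,\al_i^\vee\rangle=a_{ij}$ for all
$i,j\in\Pi$. This is a Cartan matrix of finite type, so
$\D=(P,\al_i,\al_i^\vee,\chi_i)_{i\in\Pi}$ is a QRD. Let $G$ be its reductive
group. For $i,j\in\Pi$, the indices $i$ and $j'$ lie in different components,
and they are linked only when $i=j$. So \eqref{EF} and \eqref{coprod} hold.

By proposition \ref{dense}, the $\A$-comodules form a full subcategory of
$\CC_\D$, closed under subobjects, direct sums, tensor products and duals.
Since $\CC_\D$ has the characters of $G$, the simple objects of this
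subcategory correspond to the irreducible representations of $G/N$, for a
closed normal subgroup $N$. All elements of $P$ occur as weights, so
$N\cap T=1$, and therefore $N=1$. The two categories coincide, and so do their
Hopf algebras of coefficients.
\end{proof}

\section{Equivalence between quantum groups and QRD's}
\label{equivsection}

\begin{theo}
\label{algtheo}
A cosemisimple Hopf algebra $\A$ is isomorphic to $\A_\D$ for some QRD $\D$ if
and only if it is an amenable noetherian domain with a generic Cartan torus. In
particular, such an $\A$ is a quantum $G$ for a connected reductive group $G$.
\end{theo}

\begin{proof}
The conditions are sufficient by propositions \ref{krull} and \ref{AisAD}. For
the converse, by proposition \ref{ADprop}, it remains to see that the torus of
$\A_\D$ is generic.

Choose $s$ positive on the $\al_i$. Sections \ref{shapesection} and
\ref{cellsection} apply to $\A_\D$, and $I$ and $I^2$ are the same subspaces
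as in the standard case. In that case, let $U^+$ be the positive part of the
quantized enveloping algebra. For $\nu\gg0$, the pairing
$(u,w)\mapsto\xi_\nu(uw)$ identifies $V_\nu^{\nu-\be}$ with the dual of
$U^+_\be$. Up to nonzero scalars depending on the weights, it turns the product
of $\M$ into the transpose of the braided coproduct of $U^+$. The primitive
elements of $U^+$ are spanned by the $E_i$ (\cite[thm~15]{Ro},
\cite[thm~2.9]{AS}). So $H$ is generated by the lines $H_{\al_i}$, and likewise
for $H'$.

Thus $I/I^2$ has only the weights $\pm\al_i$. By \eqref{coprod}, $S^2$
multiplies elements of $\A_\D$ of weight $\sum b_i\al_i$ by
$\prod q_i^{-b_i}$. Its eigenvalues on $I/I^2$ are therefore among the
$q_i^{\mp1}$.
\end{proof}

\begin{theo}
\label{cpttheo}
The correspondence $\D\mapsto\A_\D$ is a bijection from unitary QRD's (up to
isomorphism) onto amenable compact Hopf algebras without zero divisors whose
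Kac quotient is a torus (up to Hopf $*$-isomorphism).
\end{theo}

\begin{proof}
Let $\D$ be unitary. By proposition \ref{ADprop}, $\A_\D$ is an amenable
compact domain. Since all $q_i>1$, the formula for $S^2$ in the previous proof
shows that the coefficients $c_{\xi_\nu,w}$ and $c_{\xi,x_\nu}$ of positive
depth vanish in the Kac quotient. The $a_\nu$ become group-like there, hence
invertible. So the quotient map extends to $L=H'L_0H$, and it kills $H_+$ and
$H'_+$. The Kac quotient is thus spanned by the images of the $a_\mu$. It maps
onto $\OO(T)$, so it equals $\OO(T)$.

In particular, the Hopf algebra $\A_\D$ determines $I$, $P$ and the types of
$R_1$. By the previous proof, $R_1$ has at most one basis vector of each weight
$\pm\al_i$, and no others. By lemma \ref{derivations}, its types are then the
$(\al_i,\chi_i)$ and the $(-\al_i,\chi_i')$. The first ones are singled out by
$\chi_i(\al_i)>1$, and $|\chi_i|^2$ determines $\al_i^\vee$. So $\A_\D$
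determines $\D$.

Conversely, let $\A$ be as in the statement. Propositions \ref{cptCartan},
\ref{krull} and \ref{AisAD} give $\A\simeq\A_\D$ for some QRD $\D$. By
\eqref{twist}, $q_i=e^{s(\al_i)}$ for all $i\in\Sigma$. So we can choose $\Pi$
with $q_i>1$ for $i\in\Pi$. Moreover, two distinct indices $j,k$ have distinct
weights, since otherwise $[j,k]=q_j^2$.

The adjoint $E_i^*$ is a $\ol{\chi_i}$-derivation of weight $-\al_i$. By lemma
\ref{derivations}, $\chi_{i'}=\ol{\chi_i}$ and $F_i=\ka_iE_i^*$ for some scalar
$\ka_i$. The first equality says that $\D$ is unitary. Take a unit vector $v$
of weight $\mu$ with $E_iv=0$ and $n=\langle\mu,\al_i^\vee\rangle>0$. Then
\eqref{EF} gives $\ka_i\|E_i^*v\|^2=q_i^n-1$, so $\ka_i>0$. After rescaling
$E_i$ and $F_i$, we have $E_i^*=F_i$. The isomorphism then preserves unitary
comodules, and so it preserves the involution.
\end{proof}

For example, when $G=\SL(2)$, a unitary QRD is given by the value of $\chi_1$
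on the fundamental weight, a real number of modulus $>1$. These data give
Woronowicz's $\SU_v(2)$ with $0<|v|<1$. When $G=\SL(3)$, a QRD depends on two
continuous parameters, like Ohn's cases II.a and II$'$.a \cite{Oh1}.

\section{Further problems}
\label{outlooksection}

The following questions are not settled by our arguments.
\begin{itemize}
\item Can the absence of zero divisors be dropped from theorem \ref{cpttheo}?
Lemmas \ref{defect} and \ref{small} do not use it.
\item Can noetherianity be dropped from theorem \ref{algtheo}? It enters the
proof of sufficiency only through proposition \ref{krull}.
\item Is every amenable noetherian cosemisimple Hopf domain with a Cartan torus
a quantum $G$? Sections \ref{shapesection} and \ref{cellsection} do not use
genericity, and a positive answer would cover the ordinary reductive groups as
well.
\item The Cremmer--Gervais quantum $\SL(3)$ (case II.b of \cite{Oh1}) has no
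torus of rank two. To reach it, one would have to let different simple
comodules share a highest weight.
\item Describe the amenable compact Hopf domains with an arbitrary Kac quotient
in terms of this quotient and of a root system, which may now be infinite.
\end{itemize}

\end{document}
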